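\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{remark}{\sc Remark}

\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\T{{\mathbb T}}
\def\e{\varepsilon}
\def\p{\partial}
\def\N{{\mathcal N}}
\def\R{{\mathcal R}}
\def\K{{\mathcal K}}
\def\A{{\mathcal A}}
\def\Q{{\mathcal Q}}
\def\mP{{\mathcal P}}
\def\E{{\mathcal E}}
\def\X{{\mathcal X}}
\def\bL{{\mathbf L}}
\def\bB{{\mathbf B}}
\def\bM{{\mathbf M}}
\def\ba{{\mathbf a}}
\def\fh{{\mathfrak h}}
\def\fr{{\mathfrak r}}

\begin{document}
\title[Lifespan of water waves with vorticity]
{On the lifespan of small water waves with surface tension in the 2D Euler equations with general vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Periodic water waves of size $\e$ are known to outlive the time $\e^{-1}$ given by the local theory when the vorticity has no dynamics of its own. For irrotational flow in 2D, a lifespan of order $\e^{-2}$ was obtained by Ifrim \& Tataru \cite{IT1} for capillary waves and by Berti, Feola \& Franzoi \cite{BFF} for gravity-capillary waves; almost global solutions were found by Berti \& Delort \cite{BD}. Constant vorticity was treated by Ifrim \& Tataru \cite{IT2} and by Berti, Maspero \& Murgante \cite{BMM}, and a pair of point vortices by Su \cite{Su}. In all of these cases the Euler equations reduce to equations on the free surface, possibly coupled to an ODE, and normal forms can be applied.

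A general vorticity distribution allows no such reduction. Local well-posedness with surface tension is due to Coutand \& Shkoller \cite{CS} and Shatah \& Zeng \cite{SZ}, but little is known for longer times; the question is raised, for instance, in \cite[Section 1]{FIL}. A vorticity of size $\e$ is rearranged by its own velocity in time $\e^{-1}$, and its gradient can then grow at a double exponential rate, as shown in finite depth by Hu, Luo \& Yao \cite{HLY} (see also Tu \cite{Tu}). This obstructs any argument which keeps a high Sobolev norm of the vorticity small. The theorem of Ginsberg \& Pusateri \cite{GP} on 3D gravity waves also stops at the time scale set by the vorticity. To our knowledge, the lifespan $\e^{-2}$ has remained open for general vorticity of size $\e$. We prove it here, with no smallness condition on any derivative of the vorticity.

Let $\T=\mathbb R/2\pi\mathbb Z$, and let $\Omega(t)\subset\T\times\mathbb R$ be the region below a graph $\Gamma(t)$, with unit tangent $\tau$ and upward unit normal $\nu$. With unit density, the equations are
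\begin{subequations}\label{Euler}
\begin{alignat}{2}
u_t+u\cdot\nabla u+\nabla P&=0&&\qquad\text{in }\Omega(t)\,,\\
\div u&=0&&\qquad\text{in }\Omega(t)\,,\\
P&=\sigma H+gx_2&&\qquad\text{on }\Gamma(t)\,,\label{LY}\\
u,\ \nabla P&\to0&&\qquad\text{as }x_2\to-\infty\,,
\end{alignat}
\end{subequations}
and $\Gamma(t)$ moves with normal velocity $V=u\cdot\nu$. Here $P-gx_2$ is the pressure, $g\ge0$ is gravity, and $H$ is the curvature, positive at a crest. We rescale time so that $\sigma=1$. Data and solutions are called \emph{smooth} if they are $C^\infty$ up to the boundary and $\omega=\curl u$ has bounded support, locally uniformly in time. The support may meet $\Gamma(t)$.

Parametrize $\Gamma(t)$ with constant speed over $\T$, and let $\theta$ be the angle between $\tau$ and the horizontal. We fix $0<s<\frac14$ and set
\begin{equation}\label{energy}
E(t)=\|\theta\|_{H^{s+2}(\T)}+\|V\|_{H^{s+3/2}(\T)}+\|\omega\|_{L^1\cap L^\infty(\Omega(t))}\,.
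\end{equation}
With $\Lambda(n)=(|n|^3+g|n|)^{1/2}$, we assume that
\begin{equation}\label{nonres}
\Lambda(j+k)\ne\Lambda(j)+\Lambda(k)\qquad\text{for all integers }j,k\ge1\,.
\end{equation}
This holds for $0\le g<2$, since $\Lambda(n)/n$ then increases on the positive integers. It fails only for a discrete set of $g$, the Wilton values.

\begin{theorem}[Main result]\label{main}
Suppose that $g\ge0$ satisfies \eqref{nonres}. There are constants $\e_*,c,C>0$, depending only on $s$ and $g$, such that for all smooth data with $E(0)\le\e\le\e_*$, problem \eqref{Euler} has a smooth solution on $[0,c\e^{-2}]$, and
\[
E(t)\le C\e\qquad\text{for }0\le t\le c\e^{-2}\,.
\]
Every smooth solution with these data on a shorter interval extends to such a solution.
\end{theorem}

\begin{remark}
Let $g=0$, let $\Gamma(0)$ be flat, and let $u(0)$ be any smooth velocity, with $E(0)=M$. After rescaling, the theorem says that for $\sigma\ge(M/\e_*)^2$ the solution stays smooth for a time $c\sqrt\sigma/M^2$. We make no claim about global existence, finite depth, or the Wilton values of $g$.
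\end{remark}

The method comes from the work of Cheng, Coutand \& Shkoller \cite{CCS} on vortex sheets. There, the equations are differentiated in time in a frame which follows the interface but not all of the fluid particles. The relative velocity is tangent to the interface and causes no loss in the energy, and space regularity is recovered from the Laplace--Young condition and div-curl estimates. We also take from \cite{CCS} the construction of solutions by artificial viscosity and Tychonoff's theorem.

What is new is the use of this structure over long times. After one time differentiation, the vorticity acts on the waves at leading order through an operator which is exactly skew-symmetric. We put this operator into the generator and define the energy through the resolvent of the generator. The vorticity then enters the energy balance only through its time derivative, which is quadratic. Only the conserved norms of $\omega$ are used, as in the theory of Yudovich \cite{Yu}. The remaining cubic terms involve the waves alone, and are removed by the normal form of Shatah \cite{Sh} in the modified energy version of \cite{HITW}. The tangent angle formulation is that of \cite{HLS,Am}, and the description of fractional norms by resolvents is classical in interpolation theory.

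Section \ref{sec:not} contains the notation and the equations on the surface, and Section \ref{sec:ell} the elliptic estimates. In Section \ref{sec:kappa} we solve a regularized problem. Section \ref{sec:indep} removes the regularization and shows that a smooth solution persists while $E$ is small. Section \ref{sec:press} gives the pressure estimates, and Section \ref{sec:time} treats the time-differentiated problem. The proof is completed in Section \ref{sec:poly}.

\section{Notation}\label{sec:not}
For functions of $\alpha\in\T$, we write $|f|_b$ for the $H^b$-norm, $(f,f')=\int ff'\,d\alpha$, $\langle f\rangle$ for the mean, and $f^\circ=f-\langle f\rangle$. A prime on a function of $\alpha$ named $f$, $X$, $Y$ or $W$ is a label, not a derivative. We set $\p=\p_\alpha$. Negative powers of $\p$ and $|D|$ vanish on constants. A bilinear form $\fh$ is identified with an operator by $(\fh f,f')=\fh(f,f')$.

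An estimate in $H^{b\pm}$ or $C^{b-}$ is one which holds with index $b\pm\delta$ or $b-\delta$ for each small $\delta>0$. The notation $F=O_k(\mathcal Y)$ means $\|F\|_{\mathcal Y}\lesssim\e^k$.

Multiplication by a $C^{1-}$ function is bounded on $H^b$ for $|b|<1$, and multiplication by an $H^{3/2}$ function is bounded on $H^b$ for $|b|\le\frac32$. We use the following properties of Bony's paraproduct $T_w$, each with the corresponding norm bound (see \cite{BCD,Ta}).
\begin{itemize}
\item[(P1)] $T_w$ and $T_w^*$ have order $0$ if $w\in L^\infty$, and order $c$ if $w\in C^{-c}$, $c>0$.
\item[(P2)] If $w\in C^{1-}$, then $T_w-T_w^*$ has order $-1+$. The commutator of $T_w$ with a homogeneous Fourier multiplier of degree $j$ has order $j-1+$.
\item[(P3)] Let $w\in C^c$ and $f\in H^b$. Then $T_fw\in H^{b+c-}$ if $b\le0$, and $wf-T_wf-T_fw\in H^{b+c-}$ if $b+c>0$.
\end{itemize}

Identify $\mathbb R^2$ with $\mathbb C$ and write $\Gamma(t)=z(\T,t)$, where
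\[
z_\alpha=\ell(t)e^{i\theta}\,,\qquad \ell\langle e^{i\theta}\rangle=1\,,\qquad z_t=V\nu+U\tau\,.
\]
The origin of $\alpha$ is chosen so that $\langle U\rangle=0$. By incompressibility, $\langle V\rangle=0$. On $\Gamma$ we write $u=V\nu+\gamma\tau$, and we set
\[
S=V_\alpha+\gamma\theta_\alpha\,,\qquad\rho=\det\nabla u\,,\qquad D_t=\p_t+u\cdot\nabla\,.
\]
Let $f^\sharp$ be the bounded harmonic extension of $f$ to $\Omega$, and define
\[
\N f=\ell\,\p_\nu f^\sharp\,,\qquad\R=\N-|D|\,,\qquad(\Phi,f)=2\int_\Omega\rho f^\sharp\,dx\,.
\]
The trace of $P$ is $-\ell^{-1}\theta_\alpha+gz_2$, and is also denoted by $P$. In $\Omega$ we have $P=P^\sharp+P_0$, where $\Delta P_0=2\rho$ and $P_0=0$ on $\Gamma$. Thus $\ell\,\p_\nu P=\N P+\Phi$.

On $\Gamma$, $D_t=\p_t+\ell^{-1}(\gamma-U)\p$. Comparing $z_{t\alpha}$ with $z_{\alpha t}$, and taking components of $D_tu=-\nabla P$, we find that
\begin{subequations}\label{surf}
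\begin{gather}
\ell\theta_t=V_\alpha+U\theta_\alpha\,,\qquad U=\p^{-1}(V\theta_\alpha)\,,\qquad\ell_t=-\langle V\theta_\alpha\rangle\,,\label{theq}\\
\ell V_t+(2\gamma-U)V_\alpha+\gamma^2\theta_\alpha+\N P+\Phi=0\,,\label{Veq}\\
\ell\gamma_t+(\gamma-U)\gamma_\alpha-VS+P_\alpha=0\,.\label{gameq}
\end{gather}
\end{subequations}
In $\Omega$, since $\nabla u$ is trace-free,
\begin{equation}\label{bulk}
D_t\omega=0\,,\qquad D_t\rho=\nabla u:\nabla^2P\,.
\end{equation}
In particular, the last term of \eqref{energy} is constant in time. Finally, if $f$ does not depend on $t$, then
\begin{equation}\label{ext}
\p_tf^\sharp=-(\K f)^\sharp\,,\qquad\K f=\ell^{-1}(V\N f+Uf_\alpha)\,.
\end{equation}
Below the support of $\omega$ the velocity decays exponentially. Hence no boundary terms arise at infinite depth in the integrations by parts that follow.

\section{Elliptic and trace estimates}\label{sec:ell}
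In this section time is fixed and $E\le\e\le2\e_0$, where $\e_0$ is a small constant depending on $s$ and $g$. Note that $|\ell-1|\lesssim\e^2$.

Let $\Sigma=\T\times(-\infty,0)$, with points $\zeta=\beta+iy$. Let $Z:\Sigma\to\Omega$ be the conformal map with $Z-\zeta$ bounded and $Z(0)=z(0)$. It is smooth up to the boundary. Write $Z_\zeta=e^{A+i\Theta}$, and define $\chi$ by $Z\circ\chi=z$ and $\chi(0)=0$. The functions $A$ and $\Theta$ are conjugate and vanish at $y=-\infty$. On $y=0$,
\begin{equation}\label{conf}
\Theta=\theta\circ\chi^{-1}\,,\qquad\p_\beta\chi^{-1}=\ell^{-1}e^A\,,\qquad|A|_b=|\Theta|_b\,.
\end{equation}

\begin{lemma}\label{lemN}
We have $|A|_2+|\chi-\alpha|_3\lesssim\e$. For $|b|\le\frac32$, the operator $\R$ is bounded on $H^b$ with norm $O(\e)$, and $\N:H^{b+1}\to H^b$ is an isomorphism on functions of mean zero.
\end{lemma}
\begin{proof}
The mean of $\operatorname{Re}Z_\zeta^2=e^{2A}\cos2\Theta$ is $1$, so $|e^A|_0\lesssim1$. Differentiating \eqref{conf} once gives $|A|_1\lesssim\e$. Differentiating again gives the first claim. In particular, composition with $\chi^{\pm1}$ is bounded on $H^b$ for $|b|\le2$.

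The operator $|D|^{-1}$ has kernel $-\frac1\pi\log|e^{i\alpha}-e^{i\beta}|$. By the conformal invariance of the Dirichlet integral,
\[
(\R f,f')=-\frac1\pi\iint L\,f_\alpha(\alpha)f'_\beta(\beta)\,d\alpha\,d\beta\,,\qquad
L=\log\Big|\frac{e^{i\chi(\alpha)}-e^{i\chi(\beta)}}{e^{i\alpha}-e^{i\beta}}\Big|\,.
\]
Therefore
\begin{equation}\label{kernel}
|(\R f,f')|\lesssim\|L\|_{H^{c+c'}(\T^2)}\,|f_\alpha|_{-c}\,|f'_\alpha|_{-c'}\qquad\text{for }c,c'\ge0\,.
\end{equation}
The divided difference of $e^{in\alpha}$ is a sum of $|n|$ Fourier modes on $\T^2$, and different $n$ give different modes. So taking divided differences maps $H^{b+1/2}(\T)$ to $H^b(\T^2)$ for $b\ge0$, and $\|L\|_{H^{5/2}}\lesssim\e$. Use \eqref{kernel} with $(c,c')=(0,\frac52)$ and $(\frac52,0)$, and interpolate.
\end{proof}

\begin{lemma}\label{lemu}
For $2\le q<\infty$,
\[
\|u\|_{L^\infty}+\|\nabla u\|_{L^q}\lesssim_q\e\,,\qquad\|\nabla P_0\|_{L^\infty}+\|\nabla^2P_0\|_{L^q}\lesssim_q\e^2\,.
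\]
Consequently $\gamma=O_1(C^{1-})$, and $\rho=O_2(L^q)$ for $1\le q<\infty$.
\end{lemma}
\begin{proof}
We have $\overline{Z_\zeta}\;u\circ Z=\nabla\varphi+\nabla^\perp\psi$. Here $\varphi$ is harmonic with $\varphi_y=e^AV\circ\chi^{-1}$ on $y=0$, while $\Delta\psi=|Z_\zeta|^2\omega\circ Z$ with $\psi=0$ on $y=0$. Both gradients vanish at $y=-\infty$.

The functions $\nabla\varphi$, $\nabla^2\varphi$ and $Z_{\zeta\zeta}$ are $O(\e e^{y/2})$. The gradient of the Green function of the cylinder is $O(1+|\zeta|^{-1})$. Odd reflection and the Calder\'on--Zygmund inequality therefore give
\[
\|\nabla\psi\|_{L^\infty}\lesssim\|\Delta\psi\|_{L^1\cap L^3}\,,\qquad\|\nabla^2\psi\|_{L^q}\lesssim_q\|\Delta\psi\|_{L^q}\,.
\]
This bounds $u$. The same two inequalities apply to $P_0\circ Z$.
\end{proof}

\begin{lemma}\label{lemint}
Let $j,j'\in\{0,1,2\}$ and $|b|,|b'|\le2$, with $(j-b)_++(j'-b')_+<1$. Then for some $q<\infty$,
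\[
\int_\Omega|w|\,|\nabla^jf^\sharp|\,|\nabla^{j'}f'^{\,\sharp}|\,dx\lesssim\|w\|_{L^1\cap L^q}|f|_b|f'|_{b'}\,.
\]
The $L^1$-norm can be omitted if $j+j'\ge1$. The choice $f'=1$ is allowed.
\end{lemma}
\begin{proof}
The function $f^\sharp\circ Z$ is the Poisson extension of $f\circ\chi^{-1}$. Let $q'$ be the exponent conjugate to $q$, so that $H^{1/(2q)}\subset L^{2q'}$. For $-1<y<0$, the norm of $(\nabla^jf^\sharp)\circ Z$ in $L^{2q'}(\T)$ is then $\lesssim|y|^{-(j-b)_+-1/(2q)}|f|_b$. For large $q$, the product of the two extensions lies in $L^{q'}(\{-1<y<0\})$. For $y\le-1$ it is bounded, and it decays exponentially if $j+j'\ge1$.
\end{proof}

The next lemma is needed only for the local theory. For integers $k\ge3$, let
\[
N_k=1+|\theta|_{k+1}+|V|_{k+1/2}+\|\omega\|_{H^k(\Omega)}\,.
\]

\begin{lemma}\label{lemtame}
We have $\|\nabla u\|_{L^\infty}\lesssim\log(2+\|\nabla\omega\|_{L^\infty})$. With constants that depend on $k$ and $\|\nabla\omega\|_{L^2\cap L^\infty}$,
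\begin{gather*}
|A|_{k+1}+|\chi-\alpha|_{k+2}+|U|_{k+1}+|\gamma|_{k+1/2}+|\Phi|_{k+1/2}+\|\nabla u\|_{H^k}\lesssim N_k\,,\\
|\R f|_{k+1/2}\lesssim N_k|f_\alpha|_0\,.
\end{gather*}
\end{lemma}
\begin{proof}
The first bound is the logarithmic estimate of \cite{BKM} type for the Dirichlet problem solved by $\psi$.

Let $\tilde u=u\circ Z$ and $q=2/(1-s)$. Then $\nabla^2\varphi\in H^{1+s}(\Sigma)\subset W^{1,q}$, $\nabla^2\psi\in W^{1,q}$, and $Z_{\zeta\zeta\zeta}\in L^q$. So $\nabla\tilde u$ is bounded in $W^{1,q}\cap L^\infty$. Since $\Delta(P_0\circ Z)=2\det\nabla\tilde u$, the trace of $\p_y(P_0\circ Z)$ is bounded in $C^1$.

Thus all functions to be multiplied are bounded, and all functions to be composed are bounded in $C^1$. Moser's inequalities \cite{Ta} for products, for inverse maps, and for compositions,
\[
|f\circ\chi|_b\lesssim|f|_b+\|f\|_{C^1}|\chi-\alpha|_b\qquad(b\ge1)\,,
\]
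and their analogues in $\Sigma$, are then linear in the highest norms.

Applied to \eqref{conf}, they give $|A|_{k+1}\lesssim N_k+|A|_k$. Interpolation yields the bounds for $A$ and $\chi$. The constant coefficient problems for $\varphi$ and $\psi$ give $\|\nabla\tilde u\|_{H^k(\Sigma)}\lesssim N_k$. This bounds $\nabla u$, $\gamma$, $\det\nabla\tilde u$ in $H^k$, and $\Phi=\chi_\alpha[\p_y(P_0\circ Z)]\circ\chi$. The bound for $U$ follows from \eqref{theq}. Finally $\|L\|_{H^{k+3/2}}\lesssim N_k$, and we use \eqref{kernel} with $c=0$.
\end{proof}

\section{Solutions of a regularized $\kappa$-problem}\label{sec:kappa}
For $0\le\kappa\le1$, the $\kappa$-problem is \eqref{Euler} with \eqref{LY} replaced by
\[
P=-\ell^{-1}\theta_\alpha+gz_2+\kappa\ell^{-1/2}|D|^{1/2}V\qquad\text{on }\Gamma(t)\,.
\]
Equations \eqref{surf} and \eqref{bulk} remain valid with this $P$.

\begin{lemma}\label{lemkappa}
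Let $\kappa>0$. For smooth data with $E(0)\le\e_0$, the $\kappa$-problem has a smooth solution on $[0,t_1]$. The time $t_1$ depends only on $\kappa$, $N_3(0)$, and the depth of the support of $\omega(0)$.
\end{lemma}
\begin{proof}
The unknowns are $\vartheta=\theta^\circ$, $\hat V=\ell^{1/2}V$ and $\tilde\omega=\omega\circ Z$, with $\vartheta$ and $\hat V$ of mean zero. A small $\vartheta$ determines $\theta$ and $\ell$ through $\ell\langle e^{i\theta}\rangle=1$, and hence determines the curve up to translation. The velocity is then given by the formula in the proof of Lemma \ref{lemu}.

Let $c_Z$ be the bounded holomorphic function on $\Sigma$ with $\operatorname{Im}c_Z=e^{-A}V\circ\chi^{-1}$ on $y=0$ and $\operatorname{Re}c_Z(0)=e^{-A(0)}U(0)$. The field $w=(u\circ Z)/Z_\zeta-c_Z$ is tangent to $\p\Sigma$. We solve
\begin{equation}\label{iter}
\p_t(\vartheta,\hat V)=\ell^{-3/2}\big(\hat V_\alpha\,,\ |D|\vartheta_\alpha-\kappa|D|^{3/2}\hat V\big)+G\,,\qquad\tilde\omega_t+w\cdot\nabla\tilde\omega=0\,,
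\end{equation}
where $G_1=\ell^{-1}(U\theta_\alpha)^\circ$ and
\[
G_2=-\ell^{-1/2}\big[(2\gamma-U)V_\alpha+\gamma^2\theta_\alpha+\Phi+\R P+g|D|z_2\big]^\circ-\tfrac12\ell^{-1}\langle V\theta_\alpha\rangle\hat V\,.
\]

\emph{The fixed point.} Let $m_k=1+|\vartheta|_{k+1}+|\hat V|_{k+1/2}+\|\tilde\omega\|_{H^k(\Sigma)}$. By Lemma \ref{lemtame},
\[
|G_1|_k+|G_2|_{k-1/2}+\|\nabla w\|_{H^k}\lesssim m_k\,,
\]
with constants depending on $m_3$. Given an input path, compute $\ell$, $G$ and $w$ from it and solve the linear equations \eqref{iter}. The symbol of the linear system has eigenvalues $\frac12\ell^{-3/2}|n|^{3/2}(-\kappa\pm i\sqrt{4-\kappa^2})$. Its propagator therefore gains one derivative at the cost of a factor $C_\kappa(t-t')^{-2/3}$. Together with the $H^k$-estimate for the transport equation, this gives for $t\le1$
\[
m_k^{\rm out}(t)\le C_km_k(0)+C_k'\int_0^t(t-t')^{-2/3}\big(m_k^{\rm in}+m_k^{\rm out}\big)(t')\,dt'\,.
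\]
Here $C_k$ depends only on $k$, and $C_k'$ depends also on $\kappa$ and on the bounds for $m_3$.

Consider the convex set of continuous paths in $C^\infty$ with the given initial value which satisfy three conditions:
\begin{itemize}
\item the support of $\tilde\omega$ stays within distance $1$ of the initial support;
\item the path stays so close to its initial value in $H^{s+2}\times H^{s+3/2}\times L^\infty$ that $E\le2\e_0$;
\item $m_3\le2C_3m_3(0)$, and $m_k(t)\le2C_km_k(0)e^{\lambda_kt}$ for $k>3$.
\end{itemize}
Choose $t_1$ small, and then each $\lambda_k$ large. The set is then mapped into itself. The time derivatives of the output are bounded in every norm, so the image is relatively compact. The map is continuous, since the conformal map depends smoothly on a smooth curve. The Schauder--Tychonoff theorem gives a fixed point, and \eqref{iter} shows that it is smooth in $t$.

\emph{The fixed point solves the $\kappa$-problem.} We have $\ell\theta_t=V_\alpha+U\theta_\alpha+c_1(t)$ for some real $c_1$. Hence
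\[
\p_t(\ell e^{i\theta})=\p\big((U+iV)e^{i\theta}\big)+\big(\ell_t+\langle V\theta_\alpha\rangle+ic_1\big)e^{i\theta}\,.
\]
Taking the mean shows that the last bracket vanishes. So \eqref{theq} holds, and the curves can be placed so that $z_t=V\nu+U\tau$. Differentiating $Z\circ\chi=z$ gives $Z_t=c_ZZ_\zeta$, whence $D_t\omega=0$.

Thus $D_tu$ is curl-free and decays at depth, so $D_tu=-\nabla\tilde P$ with $\Delta\tilde P=2\rho$. Equation \eqref{Veq} holds up to a function of $t$. Hence the bounded harmonic function $\tilde P-P^\sharp-P_0$ has constant normal derivative on $\Gamma$, and is therefore constant.
\end{proof}

\section{$\kappa$-independent estimates and continuation}\label{sec:indep}
\begin{lemma}\label{lemhigh}
Let $0\le\kappa\le1$, and consider a smooth solution of the $\kappa$-problem on $[0,t_0)$ with $E\le\e_0$. Then $N_k$ is bounded on $[0,t_0)$ in terms of $k$, $t_0$ and $N_k(0)$ only.
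\end{lemma}
\begin{proof}
We have $|D_t\nabla\omega|\le|\nabla u||\nabla\omega|$. The logarithmic bound in Lemma \ref{lemtame} and Gronwall's inequality then bound $\|\nabla u\|_{L^\infty}$ and $\|\nabla\omega\|_{L^2\cap L^\infty}$. By \eqref{gameq}, $\gamma_t$ is bounded in $L^2$. The transport equation gives $\frac d{dt}\|\omega\|_{H^k}\lesssim N_k$.

Let $(\bar\theta,\bar V)=|D|^{k+1/2}(\theta,V)$. By Lemma \ref{lemtame} and the Kato--Ponce commutator estimate,
\begin{gather*}
\ell\bar\theta_t=\bar V_\alpha+U\bar\theta_\alpha+f_1\,,\\
\ell\bar V_t+(2\gamma-U)\bar V_\alpha+\gamma^2\bar\theta_\alpha-\ell^{-1}|D|\bar\theta_\alpha+\kappa\ell^{-1/2}|D|^{3/2}\bar V=f_2\,,
\end{gather*}
where $|f_1|_{1/2}+|f_2|_0\lesssim N_k$.

Test the second equation against $\bar V$. Integrate by parts in the two terms containing $\bar\theta_\alpha$, and substitute for $\bar V_\alpha$ from the first equation. The $\kappa$-term has a good sign, the coefficients $\gamma$ and $U$ are Lipschitz, and $\int|(\gamma^2)_t|\bar\theta^2\lesssim|\bar\theta|_{1/2}^2$. Hence
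\[
\frac d{dt}\Big[|\bar V|_0^2+\ell^{-1}(|D|\bar\theta,\bar\theta)-\int\gamma^2\bar\theta^2\,d\alpha\Big]\lesssim N_k^2\,.
\]
The bracket is coercive because $\gamma$ is small. Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lemlocal}
Smooth data with $E(0)\le\e_0/2$ give rise to a smooth solution of \eqref{Euler} for a short time. A smooth solution on a bounded interval $[0,t_0)$ with $E\le\e_0/2$ extends beyond $t_0$.
\end{lemma}
\begin{proof}
As long as $E\le\e_0$, Lemma \ref{lemhigh} bounds the solutions of the $\kappa$-problem and their time derivatives in all norms, uniformly in $\kappa$. The support of $\omega$ moves with bounded speed. So $E\le\e_0$ persists for a time independent of $\kappa$, and Lemma \ref{lemkappa} can be iterated up to that time. A subsequence converges to a smooth solution as $\kappa\to0$.

For the second claim, Lemma \ref{lemhigh} with $\kappa=0$ shows that the solution has a limit in $C^\infty$ as $t\to t_0$. We restart from this limit.
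\end{proof}

\section{Estimates for the pressure and its time derivatives}\label{sec:press}
In this section and the next, we consider a smooth solution of \eqref{Euler} with $E(t)\le\e\le\e_0$. All constants depend only on $s$ and $g$.

Lemmas \ref{lemu} and \ref{lemint} give $\Phi=O_2(H^{1-})$. From \eqref{surf} and the product rules we then obtain
\begin{equation}\label{basic}
\begin{gathered}
|\ell_t|\lesssim\e^2\,,\qquad U=O_2(H^{s+2})\,,\qquad\theta_t,\,S=O_1(H^{s+1/2})\,,\\
P_\alpha,\,V_t=O_1(H^s)\,,\qquad U_t=\p^{-1}(V_t\theta_\alpha+V\theta_{t\alpha})=O_2(H^{s+1/2})\,.
\end{gathered}
\end{equation}
Define $\xi=\N^{-1}(\ell V_t)$, so that $\p_\nu\xi^\sharp=V_t$. By \eqref{Veq} and Lemma \ref{lemN},
\begin{equation}\label{Pxi}
P^\circ+\xi=O_2(H^{s+3/2})\,.
\end{equation}
Let $\mP_0=1+g|D|^{-2}$. Since $\p_tz_2=V\cos\theta+U\sin\theta$,
\begin{equation}\label{Pt}
V=\p^{-1}\theta_t+O_3(H^{s+3/2})\,,\qquad P_t=-\ell^{-1}\p\mP_0\theta_t+O_3(H^{s+1})\,.
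\end{equation}
With $\eta=\frac12\gamma^2-U\gamma=O_2(C^{1-})$, equation \eqref{gameq} and estimate \eqref{Pxi} give
\begin{equation}\label{gamt}
\ell\gamma_t=\xi_\alpha-\eta_\alpha+O_2(H^{s+1/2})\,.
\end{equation}
It follows that
\begin{equation}\label{slowcoef}
\gamma_t=O_1(H^{0-})\,,\qquad\eta_t,\,(\gamma^2)_t=O_2(H^{0-})\,,\qquad S_t=O_1(H^{-1})\,.
\end{equation}

For a function $w$ on $\T$, define
\[
\fh_w(f,f')=\int w\big(|D|f\,|D|f'-f_\alpha f'_\alpha\big)\,d\alpha\,.
\]

\begin{lemma}\label{lemhankel}
Let $|d|<1$. On $H^{1/2+d}\times H^{1/2-d}$, the forms $\fh_w$ and
\[
\int w\big(f_\alpha|D|f'+f'_\alpha|D|f\big)\,d\alpha
\]
have norm $\lesssim|w|_{3/2}$. Replacing $|D|$ by $\N$ changes them by $O(\e|w|_{3/2})$. Moreover, $\N_t=-\fh_V+O(\e^2)$ in the same norm.
\end{lemma}
\begin{proof}
Both symbols vanish unless the frequencies $n,n'$ of $f,f'$ have the same sign, and both are at most $2|nn'|$. By the Cauchy--Schwarz inequality, it suffices to note that
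\[
\sum_{n,n'>0}|\hat w(n+n')|^2\,n^{1-2d}\,n'^{\,1+2d}\lesssim|w|_{3/2}^2\,.
\]
The second claim holds because $\R$ is $O(\e)$ on $H^{1/2\pm d}$. Differentiating $(\N f,f')=\int_\Omega\nabla f^\sharp\cdot\nabla f'^{\,\sharp}$ and using \eqref{ext} gives
\[
\ell(\N_tf,f')=-\int V(\N f\,\N f'-f_\alpha f'_\alpha)-\int U(f_\alpha\N f'+f'_\alpha\N f)\,,
\]
which implies the last claim.
\end{proof}

Two cubic terms below are too rough to be estimated directly. We call a time-dependent distribution $\fr$ \emph{slow} if
\[
\fr=O_3(H^{0-})\qquad\text{and}\qquad\fr_t=O_3(H^{-1-})\,.
\]
Thus a time derivative of a slow term costs one space derivative, whereas it costs $\frac32$ derivatives for a capillary wave.

\begin{lemma}\label{lemPhi}
There are slow distributions $\fr_1$ and $\fr_2$ such that, up to terms $O_3(H^s)$,
\[
(\Phi_t,f)=-2\int_\Omega(\nabla u:\nabla^2\xi^\sharp)f^\sharp\,dx+(\fr_1,f)\,,\qquad2\gamma_tS=2\ell^{-1}\xi_\alpha S+\fr_2\,.
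\]
\end{lemma}
\begin{proof}
By \eqref{bulk} and \eqref{ext},
\[
(\Phi_t,f)=2\int_\Omega(\nabla u:\nabla^2P)f^\sharp\,dx+(\fr_1,f)\,,
\]
where
\[
(\fr_1,f)=2\int_\Omega\rho\,u\cdot\nabla f^\sharp\,dx-(\Phi,\K f)\,.
\]
Write $\nabla^2P=-\nabla^2\xi^\sharp+\nabla^2(P+\xi)^\sharp+\nabla^2P_0$. By \eqref{Pxi} and Lemmas \ref{lemu} and \ref{lemint}, the last two terms contribute $O(\e^3|f|_{-s})$.

The operator $\K$ maps $H^{b+1}$ to $H^b$ with norm $O(\e)$ for $|b|\le1$. So Lemma \ref{lemint} gives $\fr_1=O_3(H^{0-})$ and $\Phi_t=O_2(H^{0-})$. Differentiating once more,
\begin{align*}
(\p_t\fr_1,f)={}&2\int_\Omega\big[(\nabla u:\nabla^2P)u-\rho\nabla P\big]\cdot\nabla f^\sharp\,dx-(\Phi_t,\K f)-(\Phi,\K_tf)\\
&+2\int_\Omega\rho\,\big[u\otimes u:\nabla^2f^\sharp-u\cdot\nabla(\K f)^\sharp\big]\,dx\,.
\end{align*}
Let $f\in H^{1+}$. Both integrals are $O(\e^3|f|_{1+})$, by Lemmas \ref{lemu} and \ref{lemint} and the bound $P^\circ=O_1(H^{s+1})$. So is $(\Phi_t,\K f)$. By \eqref{basic} and Lemma \ref{lemhankel}, $\|\K_tf\|_{L^1}\lesssim\e|f|_1$, and $\Phi=O_2(L^\infty)$. Hence $\fr_1$ is slow.

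For the second identity, use \eqref{gamt} and set $\fr_2=-2\ell^{-1}T_S\eta_\alpha$. By (P1) and (P3),
\[
S\eta_\alpha-T_S\eta_\alpha=O_3(H^{s+1/2-})\,.
\]
Also $\fr_2=O_3(H^{0-})$. Finally, \eqref{slowcoef}, (P1) and (P3) give $T_{S_t}\eta_\alpha+T_S\eta_{t\alpha}=O_3(H^{-1-})$.
\end{proof}

\section{Estimates for the time-differentiated problem}\label{sec:time}
\subsection{The skew-symmetric structure}
Define
\[
\A(f,f')=\ell^{-1}\int\gamma\,(f_\alpha\N f'-f'_\alpha\N f)\,d\alpha+\int_\Omega\omega\,\nabla^\perp f^\sharp\cdot\nabla f'^{\,\sharp}\,dx\,,
\]
where $\nabla^\perp=(-\p_2,\p_1)$. This form is skew-symmetric, and
\begin{equation}\label{Abound}
|\A(f,f')|\lesssim\e|f|_{1+b}|f'|_{1-b}\qquad\text{for }|b|\le\tfrac12\,.
\end{equation}

\begin{lemma}\label{lemid}
For all smooth $f$,
\begin{multline*}
(2\gamma V_{t\alpha}+2\ell^{-1}\xi_\alpha S,f)-2\int_\Omega(\nabla u:\nabla^2\xi^\sharp)f^\sharp\,dx\\
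=\A(\xi,f)+\ell^{-1}\int V(\N\xi\,\N f-\xi_\alpha f_\alpha)\,d\alpha-2(\theta_\alpha VV_t,f)\,.
\end{multline*}
\end{lemma}
\begin{proof}
Let $\ba=\nabla\xi^\sharp$, with components $a_\tau=\ell^{-1}\xi_\alpha$ and $a_\nu=V_t$ on $\Gamma$. The field $J=u\cdot\nabla\ba+\ba\cdot\nabla u$ satisfies
\[
\div J=2\nabla u:\nabla^2\xi^\sharp\,,\qquad J=\nabla(u\cdot\ba)+\omega\,\ba^\perp\,.
\]
Therefore
\[
-2\int_\Omega(\nabla u:\nabla^2\xi^\sharp)f^\sharp=-(\ell J\cdot\nu,f)+(\gamma a_\tau+Va_\nu,\N f)+\int_\Omega\omega\,\ba^\perp\cdot\nabla f^\sharp\,.
\]
Since $u$ and $\ba$ are divergence-free, $\nu\cdot\p_\nu u=-\tau\cdot\p_\tau u$, and likewise for $\ba$. Using $\tau_\alpha=\theta_\alpha\nu$, we get
\[
\ell J\cdot\nu=\gamma(\p a_\nu+\theta_\alpha a_\tau)-V(\p a_\tau-\theta_\alpha a_\nu)+a_\tau S-a_\nu(\gamma_\alpha-\theta_\alpha V)\,.
\]
Hence
\[
2\gamma\,\p a_\nu+2a_\tau S-\ell J\cdot\nu=\p(\gamma a_\nu+Va_\tau)-2\theta_\alpha Va_\nu\,.
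\]
An integration by parts on $\T$ gives the result.
\end{proof}

\subsection{The equation for the time derivatives}
Let $\X^b$ be the space of pairs $W=(X,Y)$ of mean zero in $H^b\times H^{b-1/2}$, with norm $\|\cdot\|_b$. Set $r=s+\frac12$. On functions of mean zero, define the symmetric operators
\[
\Q f=\tfrac12\big(T_{\gamma^2}|D|^{-1}f+|D|^{-1}T^*_{\gamma^2}f\big)^\circ\,,\qquad\mP=\mP_0-\ell\Q\,.
\]
By (P1) and \eqref{slowcoef}, $\Q$ has order $-1$ and $\Q_t$ has order $-\frac12+$, both with norm $O(\e^2)$. The generator and the quadratic term of the time-differentiated problem are
\begin{gather*}
\bL W=\Big(Y_\alpha+\ell^{1/2}(UX_\alpha)^\circ\,,\ \ \N\p\mP X+\ell^{1/2}\p(UY)-\ell^{3/2}\A\N^{-1}Y\Big)\,,\\
Q(W,W')=\big(0\,,\ -2\fh_{\p^{-1}X}|D|^{-1}Y'\big)\,.
\end{gather*}

\begin{lemma}\label{lemW}
There is $K=O_3(H^{2-})$ such that $W=(X,Y)=(\theta_t^\circ-K,\ \ell^{1/2}V_t)$ satisfies
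\begin{equation}\label{Weq}
\ell^{3/2}W_t=\bL W+F\,,\qquad F=Q(W,W)+O_3(\X^r)\,.
\end{equation}
Moreover $W=O_1(\X^r)$, $Q(W,W)=O_2(\X^r)$, and
\begin{equation}\label{recover}
|\theta|_{s+2}+|V|_{s+3/2}\lesssim\|W\|_r+\e^2\,.
\end{equation}
\end{lemma}
\begin{proof}
Differentiate \eqref{Veq} in time. By \eqref{basic},
\[
\ell V_{tt}=-\N P_t-\gamma^2\theta_{t\alpha}+\p(UV_t)-\N_tP-\big[2\gamma V_{t\alpha}+2\gamma_tS+\Phi_t\big]+O_3(H^s)\,.
\]
We evaluate the terms modulo $O_3(H^s)$.

By (P2) and (P3), $\gamma^2\theta_{t\alpha}=|D|\p\Q\theta_t^\circ$ up to $O_3(H^{s+1/2-})$. By Lemma \ref{lemN}, $|D|$ can be replaced by $\N$ here. With \eqref{Pt}, the first two terms therefore give $\ell^{-1}\N\p\mP\theta_t^\circ$.

By \eqref{Pxi} and Lemma \ref{lemhankel} with $d=r$, the term $\N_tP$ gives $\fh_V\xi$. By Lemmas \ref{lemPhi}, \ref{lemid} and \ref{lemhankel}, the bracket gives $\A\xi+\fh_V\xi+\fr$, where $\fr=\fr_1+\fr_2$ is slow. Since $\xi=\ell^{1/2}\N^{-1}Y$, we arrive at
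\[
\ell^{3/2}Y_t=\N\p\mP\theta_t^\circ+\ell^{1/2}\p(UY)-\ell^{3/2}\A\N^{-1}Y-2\fh_V|D|^{-1}Y-\ell\fr^\circ+O_3(H^s)\,.
\]
Differentiating \eqref{theq} gives
\[
\ell^{3/2}\theta_{tt}=Y_\alpha+\ell^{1/2}U\theta_{t\alpha}+O_3(H^{s+1/2})\,.
\]

Let $K=\ell\,\p^{-1}|D|^{-1}\fr$. Then $K=O_3(H^{2-})$, and each of
\[
K_t\,,\qquad UK_\alpha\,,\qquad\N\p\mP K-\ell\fr^\circ
\]
is $O_3(H^{1-})$. So the substitution $\theta_t^\circ=X+K$ removes $\fr$. By \eqref{Pt},
\begin{equation}\label{VX}
V=\p^{-1}X+O_3(H^{s+3/2})\,,
\end{equation}
and \eqref{Weq} follows. The bounds for $W$ and $Q$ follow from \eqref{basic} and Lemma \ref{lemhankel}.

Estimate \eqref{VX} proves \eqref{recover} for $V$. For $\theta$, the Laplace--Young condition gives $P_\alpha=-\theta_{\alpha\alpha}+g\theta+O_3(H^s)$, while $|P_\alpha|_s\lesssim|Y|_s+\e^2$ by \eqref{Pxi}. Finally, $\langle\theta\rangle=\langle\theta-\sin\theta\rangle=O(\e^3)$.
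\end{proof}

\subsection{Bounds for the generator}
Let
\[
\E(W',W'')=(\mP X',X'')+(\N^{-1}Y',Y'')\,.
\]
This is an inner product on $\X^0$, and it extends to $\X^{-3/4}\times\X^{3/4}$. The flat versions of $\E$ and $\bL$ are
\[
\E_0(W',W'')=(\mP_0X',X'')+(|D|^{-1}Y',Y'')\,,\qquad\bL_0W'=(Y'_\alpha\,,\ |D|\p\mP_0X')\,.
\]
We have $\E=\E_0+O(\e)$ on $\X^0$. The operator $\bL_0$ is skew with respect to $\E_0$, and has eigenvalues $\pm i\Lambda(n)$ on the $n$th Fourier mode.

Let $\bB=\bL-\bL_0$, and let $\mathcal L$ be the space of bounded operators from $\X^{3/4}$ to $\X^{-3/4}$. Define
\begin{gather*}
\mathfrak a_w(f,f')=\int w\big(f_\alpha|D|f'-f'_\alpha|D|f\big)\,d\alpha\,,\\
\E_1[W](W',W'')=\fh_{\p^{-1}X}\big(|D|^{-1}Y',|D|^{-1}Y''\big)\,,\\
\bL_1[W]W'=\big(0\,,\ -\fh_{\p^{-1}X}\p\mP_0X'-\mathfrak a_{\p|D|^{-1}Y}|D|^{-1}Y'\big)\,.
\end{gather*}
The last two are linear in $W$ and do not contain the vorticity.

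\begin{lemma}\label{lemL}
Let $W$ be as in Lemma \ref{lemW}. Then:
\begin{itemize}
\item[(a)] $\bB=O_1(\mathcal L)$ and $\bB W=O_2(\X^{r-1})$.
\item[(b)] $|\E(\bL W',W')|\lesssim\e^2\|W'\|_0^2$ for $W'\in\X^{3/4}$.
\item[(c)] As forms on $\X^0$, $\E_1[W]=O(\e)$ and $\E_t=\E_1[W]+O(\e^2)$.
\item[(d)] $\bL_1[W]=O_1(\mathcal L)$ and $\bL_t=\bL_1[W]+O_2(\mathcal L)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have $\N\p\mP-|D|\p\mP_0=\R\p\mP-\ell|D|\p\Q$. This operator and the terms containing $U$ have order one and norm $O(\e)$. For $\A$, use \eqref{Abound} with $b=0$ and $b=s$.

(b) Let $f=\N^{-1}Y'$. The terms $(Y'_\alpha,\mP X')$ and $(\N\p\mP X',f)$ cancel, and $\A(f,f)=0$. What remains is $\ell^{1/2}$ times
\[
-\tfrac12\int U_\alpha X'^2+\big(UX'_\alpha,(\mP-1)X'\big)-\int Uf_\alpha\N f\,.
\]
Here $U=O_2(H^{s+2})$, and $\mP-1$ has order $-1$. The last integral is covered by Lemma \ref{lemhankel} with $d=0$.

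(c) This follows from $(\N^{-1})_t=-\N^{-1}\N_t\N^{-1}$, Lemma \ref{lemhankel}, \eqref{VX}, and the bound for $\Q_t$.

(d) Let $X'\in H^{3/4}$ and $Y'\in H^{1/4}$. By \eqref{basic}, the terms $U_tX'_\alpha$ and $\p(U_tY')$ contribute $O_2(\mathcal L)$. So does $\N\p\mP_tX'$, since $\N\p\mP_t$ has order $\frac32+$. So do all terms containing $\ell_t$. Lemma \ref{lemhankel} with $d=-\frac34$ and \eqref{VX} show that $\N_t\p\mP X'$ equals $-\fh_{\p^{-1}X}\p\mP_0X'$ up to such an error.

It remains to differentiate $\A\N^{-1}$. By Lemma \ref{lemhankel}, $\N_t:H^{5/4}\to H^{1/4}$ has norm $O(\e)$. So the terms in which the derivative falls on $\N$ or $\N^{-1}$ are $O(\e^2)$.

Let $f,f'\in H^{5/4}$. Since $D_t\omega=0$, the time derivative of the interior part of $\A(f,f')$ is
\[
\int_\Omega\omega\,\Big[u\cdot\nabla\big(\nabla^\perp f^\sharp\cdot\nabla f'^{\,\sharp}\big)-\nabla^\perp(\K f)^\sharp\cdot\nabla f'^{\,\sharp}-\nabla^\perp f^\sharp\cdot\nabla(\K f')^\sharp\Big]\,dx\,.
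\]
By Lemma \ref{lemint}, this is $O(\e^2|f|_{5/4}|f'|_{5/4})$.

The last term is $\ell^{-1}\int\gamma_t(f_\alpha\N f'-f'_\alpha\N f)$. By \eqref{gamt},
\[
\gamma_t=\p|D|^{-1}Y+O_2(L^2)+O_2(C^{0-})\,.
\]
A product of two $H^{1/4}$ functions lies in $L^2\cap B^{1/4}_{1,\infty}$, and so can be paired with both $L^2$ and $C^{0-}$. Hence this term equals $\mathfrak a_{\p|D|^{-1}Y}(f,f')$ up to $O(\e^2|f|_{5/4}|f'|_{5/4})$. The same estimates bound $\bL_1[W]$.
\end{proof}

\subsection{An energy built from the resolvent}
Let $a=2r/3$, so that $\frac13<a<\frac12$. For families $(G_\lambda)_{\lambda\ge1}$ in $\X^0$, set
\[
d\mu=\lambda^{2a-1}\,d\lambda\,,\qquad[\![G]\!]^2=\int_1^\infty\|G_\lambda\|_0^2\,d\mu\,.
\]
Let $R^0_\lambda=(\lambda-\bL_0)^{-1}$ and $\Pi^0_\lambda=1-\lambda R^0_\lambda$. On the $n$th mode, these operators multiply $\E_0$-lengths by
\[
(\lambda^2+\Lambda(n)^2)^{-1/2}\qquad\text{and}\qquad h_\lambda(n)=\Lambda(n)(\lambda^2+\Lambda(n)^2)^{-1/2}\,,
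\]
respectively. Since $\Lambda(n)\approx|n|^{3/2}$ and $0<a<\frac12$, Plancherel's theorem gives
\begin{gather}
[\![\Pi^0G]\!]\approx\|G\|_r\,,\qquad\int_1^\infty\lambda\|R^0_\lambda G\|_{3/4}^2\,d\mu\lesssim\|G\|_r^2\,,\label{flat}\\
\|R^0_\lambda G\|_{3/4}+\lambda^{1/2}\|R^0_\lambda G\|_0\lesssim\|G\|_{-3/4}\,.\notag
\end{gather}
Consequently, for any family $\bM_\lambda\in\mathcal L$,
\begin{equation}\label{sandwich}
[\![\lambda R^0\bM R^0G]\!]\lesssim\sup_\lambda\|\bM_\lambda\|_{\mathcal L}\,\|G\|_r\,.
\end{equation}

By Lemma \ref{lemL}(a), $R^0_\lambda\bB$ has norm $O(\e)$ on $\X^{3/4}$. So $\lambda-\bL:\X^{3/4}\to\X^{-3/4}$ is invertible, with inverse
\[
R_\lambda=R^0_\lambda+R^0_\lambda\bM_\lambda R^0_\lambda\,,\qquad\bM_\lambda=\bB(1-R^0_\lambda\bB)^{-1}=O_1(\mathcal L)\,.
\]
Lemma \ref{lemL}(d) then gives $R_\lambda\bL_tR_\lambda=R^0_\lambda\big(\bL_1[W]+O_2(\mathcal L)\big)R^0_\lambda$. With $\Pi_\lambda=1-\lambda R_\lambda$, estimate \eqref{sandwich} yields
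\begin{equation}\label{compare}
[\![(\Pi-\Pi^0)G]\!]\lesssim\e\|G\|_r\,,\qquad[\![\lambda R\bL_tRW-\lambda R^0\bL_1[W]R^0W]\!]\lesssim\e^3\,.
\end{equation}

Set $W_\lambda=\Pi_\lambda W$ and
\[
\mathfrak E(t)=\tfrac12\int_1^\infty\E(W_\lambda,W_\lambda)\,d\mu\,.
\]
By \eqref{flat} and \eqref{compare}, $\mathfrak E\approx\|W\|_r^2$.

The solution is smooth, so $W_\lambda$ is a $C^1$ function of $t$ with values in $\X^{3/4}$. Since $\Pi_\lambda$ commutes with $\bL$, equation \eqref{Weq} gives
\[
\p_tW_\lambda=\ell^{-3/2}(\bL W_\lambda+\Pi_\lambda F)-\lambda R_\lambda\bL_tR_\lambda W\,.
\]
Pair this with $W_\lambda$ in $\E$ and integrate in $t$ and $\lambda$. By Lemma \ref{lemL}(b), the term containing $\bL W_\lambda$ contributes $O(\e^4)$ to $d\mathfrak E/dt$. The other terms, including the one containing $\E_t$, are $O(\e^3)$. By Lemma \ref{lemL}(c), \eqref{Weq} and \eqref{compare}, replacing each factor in them by its leading part costs $O(\e^4)$. Thus
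\begin{equation}\label{cubic}
\frac{d\mathfrak E}{dt}=\mathcal T(W,W,W)+O(\e^4)\,,
\end{equation}
where
\begin{align*}
\mathcal T(W^1,W^2,W^3)=\int_1^\infty\Big[&\tfrac12\E_1[W^1](\Pi^0_\lambda W^2,\Pi^0_\lambda W^3)+\E_0\big(\Pi^0_\lambda Q(W^1,W^2),\Pi^0_\lambda W^3\big)\\
&-\lambda\E_0\big(R^0_\lambda\bL_1[W^1]R^0_\lambda W^2,\Pi^0_\lambda W^3\big)\Big]\,d\mu\,.
\end{align*}
This form does not depend on $t$ or on the vorticity, and it is translation invariant.

\subsection{Removing the cubic terms}
\begin{lemma}\label{lemNF}
There is a trilinear form $\mathcal C$ such that
\[
\mathcal C(W,W,W)=O(\e^3)\,,\qquad\frac d{dt}\,\mathcal C(W,W,W)=\mathcal T(W,W,W)+O(\e^4)\,.
\]
\end{lemma}
\begin{proof}
Expand each argument in an $\E_0$-orthonormal basis of eigenvectors of $\bL_0$. A unit vector of frequency $n$ has $|\hat X|\lesssim1$ and $|\hat Y|\lesssim|n|^{1/2}$. Only triples of nonzero frequencies with $n_1+n_2+n_3=0$ contribute to $\mathcal T$. Let $m$ and $M$ be the smallest and the largest of the $|n_i|$. The middle one is $M-m\ge M/2$.

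\emph{The symbol of $\mathcal T$.} The symbol of $\fh$ vanishes unless $|n_1|=M$. So the symbols of $\E_1$ and $\E_0(Q,\cdot)$ are
\[
\lesssim|n_2n_3|^{1/2}/M\le(m/M)^{1/2}\,.
\]
In $\mathcal T$ they are multiplied by factors of size at most $h_\lambda(M)^2$.

The symbol of $\E_0(\bL_1\cdot,\cdot)$ is
\[
\lesssim|n_2|^2|n_3|^{1/2}/M+|n_1n_2n_3|^{1/2}\lesssim(m/M)^{1/2}M^{3/2}\,.
\]
One of $|n_2|,|n_3|$ is at least $M/2$. So the accompanying factor satisfies
\[
\frac{\lambda\,h_\lambda(n_3)}{(\lambda^2+\Lambda(n_2)^2)^{1/2}(\lambda^2+\Lambda(n_3)^2)^{1/2}}\lesssim M^{-3/2}h_\lambda(M)^2\,.
\]
Since $\int_1^\infty h_\lambda(M)^2\,d\mu\approx M^{2r}$, the symbol $\mathfrak t$ of $\mathcal T$ satisfies
\[
|\mathfrak t|\lesssim(m/M)^{1/2}M^{2r}\,.
\]
As $r>\frac12$, Young's inequality gives $|\mathcal T(W,W,W)|\lesssim\|W\|_r^3$.

\emph{The divisors.} For every choice of signs, we claim that
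\begin{equation}\label{divisor}
|\pm\Lambda(n_1)\pm\Lambda(n_2)\pm\Lambda(n_3)|\gtrsim mM^{1/2}\,.
\end{equation}
Put $j=m$ and $k=M-m\ge j$. Apart from $\pm[\Lambda(j+k)-\Lambda(k)-\Lambda(j)]$, all combinations have modulus at least $\Lambda(j+k)-\Lambda(k)\gtrsim jk^{1/2}$. Since $\Lambda(n)=|n|^{3/2}+O(g)$,
\[
\Lambda(j+k)-\Lambda(k)-\Lambda(j)\ge\tfrac32jk^{1/2}-j^{3/2}-Cg\ge\tfrac12jk^{1/2}-Cg\,.
\]
This proves \eqref{divisor} for all but finitely many pairs $(j,k)$. These pairs are covered by \eqref{nonres}.

\emph{The correction.} Let $\mathcal C$ have the symbol $\mathfrak t$ divided by the sum of the three eigenvalues. Then
\[
\mathcal C(\bL_0W,W,W)+\mathcal C(W,\bL_0W,W)+\mathcal C(W,W,\bL_0W)=\mathcal T(W,W,W)\,,
\]
and the symbol of $\mathcal C$ is $\lesssim m^{-1/2}M^{2r-1}$. It follows that
\begin{equation}\label{Cbound}
|\mathcal C(G,W,W)|\lesssim\|G\|_{r-1}\|W\|_r^2\,,
\end{equation}
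and likewise with $G$ in the other positions. Indeed, if $G$ carries one of the two large frequencies, we use Young's inequality with the coefficients of $W$ in $\ell^1(\mathbb Z)$. If $G$ carries the small frequency, we use $m^{-1/2}M^{-1}\le m^{-3/2}$ and $\sum|n|^{-3/2}|G_n|\lesssim\|G\|_{r-1}$, where $G_n$ denotes the coefficients of $G$.

By Lemmas \ref{lemW} and \ref{lemL}(a),
\[
W_t=\ell^{-3/2}\big(\bL_0W+O_2(\X^{r-1})\big)\,.
\]
Since $\ell=1+O(\e^2)$, the lemma follows from \eqref{Cbound}.
\end{proof}

\section{A polynomial-type inequality and the proof of the main result}\label{sec:poly}
Consider a smooth solution on $[0,t]$, and let $\bar E=\sup_{[0,t]}E\le\e_0$. We apply Section \ref{sec:time} with $\bar E$ in place of $\e$. By \eqref{cubic} and Lemma \ref{lemNF},
\[
\Big|\frac d{dt}\big[\mathfrak E-\mathcal C(W,W,W)\big]\Big|\lesssim\bar E^4\,.
\]
At time zero, the fixed-time estimates of Lemma \ref{lemW} give $\mathfrak E(0)\lesssim E(0)^2$. We integrate in time, use \eqref{recover}, and recall that the norms of $\omega$ are conserved. This gives
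\begin{equation}\label{poly}
\bar E^2\le C_0\big(E(0)^2+\bar E^3+t\,\bar E^4\big)\,,
\end{equation}
where $C_0\ge1$ depends only on $s$ and $g$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $C=2\sqrt{C_0}$ and $c=C^{-4}$. Choose $\e_*$ so that $C\e_*\le\e_0/2$ and $C^3\e_*\le1$.

Suppose that a smooth solution satisfies $\bar E\le C\e$ on $[0,t]$, where $t\le c\e^{-2}$. Then \eqref{poly} gives
\[
\bar E^2\le3C_0\e^2<(C\e)^2\,.
\]
By continuity, every smooth solution with $E(0)\le\e$ satisfies $E\le C\e\le\e_0/2$ for as long as it exists within $[0,c\e^{-2}]$. By Lemma \ref{lemlocal}, such a solution exists for a short time. By the same lemma, no maximal extension of it can end at a time $t_0\le c\e^{-2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} D.M. Ambrose, \emph{Well-posedness of vortex sheets with surface tension}, SIAM J. Math. Anal. 35 (2003).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
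\bibitem{BKM} J.T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{BD} M. Berti and J.-M. Delort, \emph{Almost Global Solutions of Capillary-Gravity Water Waves Equations on the Circle}, Springer, 2018.
\bibitem{BFF} M. Berti, R. Feola and L. Franzoi, \emph{Quadratic life span of periodic gravity-capillary water waves}, Water Waves 3 (2021).
\bibitem{BMM} M. Berti, A. Maspero and F. Murgante, \emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024).
\bibitem{CCS} C.H.A. Cheng, D. Coutand and S. Shkoller, \emph{On the motion of vortex sheets with surface tension in three-dimensional Euler equations with vorticity}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007).
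\bibitem{FIL} C. Fefferman, A.D. Ionescu and V. Lie, \emph{On the absence of splash singularities in the case of two-fluid interfaces}, Duke Math. J. 165 (2016).
\bibitem{GP} D. Ginsberg and F. Pusateri, \emph{Long time regularity for 3d gravity waves with vorticity}, arXiv preprint, 2024.
\bibitem{HLS} T.Y. Hou, J.S. Lowengrub and M.J. Shelley, \emph{Removing the stiffness from interfacial flows with surface tension}, J. Comput. Phys. 114 (1994).
\bibitem{HLY} Z. Hu, C. Luo and Y. Yao, \emph{Small scale creation for 2D free boundary Euler equations with surface tension}, Ann. PDE 10 (2024).
\bibitem{HITW} J.K. Hunter, M. Ifrim, D. Tataru and T.K. Wong, \emph{Long time solutions for a Burgers--Hilbert equation via a modified energy method}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{IT1} M. Ifrim and D. Tataru, \emph{The lifespan of small data solutions in two dimensional capillary water waves}, Arch. Ration. Mech. Anal. 225 (2017).
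\bibitem{IT2} M. Ifrim and D. Tataru, \emph{Two-dimensional gravity water waves with constant vorticity, I: Cubic lifespan}, Anal. PDE 12 (2019).
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{SZ} J. Shatah and C. Zeng, \emph{Local well-posedness for fluid interface problems}, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{Su} Q. Su, \emph{Long time behavior of 2D water waves with point vortices}, Comm. Math. Phys. 380 (2020).
\bibitem{Ta} M.E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.
\bibitem{Tu} Y. Tu, \emph{Small scale creation in 2D gravity-capillary water waves with vorticity}, arXiv:2604.19380.
\bibitem{Yu} V.I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\end{thebibliography}

\end{document}
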